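\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\md}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\tH}{\widetilde H}
\newcommand{\CL}{\mathcal L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{exm}{Example}

\title[KPZ Exponents without Skew-Symmetry]{KPZ Exponents for Competing Brownian Particles\\ without Skew-Symmetry}
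\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider competing Brownian particles with asymmetric collisions, in which the upper particle always receives the larger share of the push. The diffusion and collision coefficients may depend on the rank in an arbitrary way, subject only to uniform bounds. The stationary gap distribution is then in general not a product measure, and no formula for it is known. We prove that all these systems have the Kardar--Parisi--Zhang exponents $1/3$ and $2/3$, with upper and lower bounds that match up to constants. In the stationary Atlas model, and in two-sided driftless systems, the variance of $Y_n(t)-Y_m(s)$ has the order of $(n-m)^{2/3}$ plus the distance to the characteristic. When driftless particles start from a single point, the $n$th particle has variance of order $tn^{-1/3}$.
\end{abstract}

\maketitle

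\section{Introduction and Main Results}

Let $Y_1(t)\le Y_2(t)\le\ldots$ be the ranked particles of the Atlas model. They move as independent Brownian motions between collisions, the lowest one has a positive drift, and two colliding particles are pushed apart by equal amounts. Pal and Pitman \cite{PP} and Sarantsev and Tsai \cite{ST} found stationary distributions for the gaps of this system, all of them products of exponentials. Under the Pal--Pitman distribution the fluctuations are Gaussian, of size $t^{1/4}$ \cite{DT}.

If the push is shared unequally, the system is expected to belong to the Kardar--Parisi--Zhang (KPZ) universality class \cite{SS}. Universality means that the details of the coefficients should not matter. The product form of the stationary gaps, however, depends on an algebraic identity between the coefficients, and is destroyed by an arbitrarily small perturbation. In this paper we establish the KPZ exponents without knowing the stationary gap distribution.

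\subsection{Competing Brownian particles with asymmetric collisions}

Let the set of ranks $I$ be $\{1,\ldots,N\}$, $\Z_{>0}$ or $\Z$. Let $B_k$, $k\in I$, be independent standard Brownian motions with respect to a common filtration.

\begin{defn}
Continuous adapted processes $Y_k$, $k\in I$, form a \emph{system of competing Brownian particles with asymmetric collisions} if the \emph{gaps} $Z_k:=Y_{k+1}-Y_k$ are nonnegative and
\begin{equation}\label{eq:sde}
\md Y_k(t)=g_k\,\md t+\sigma_k\,\md B_k(t)+p_{k-1}\,\md L_{k-1}(t)-q_k\,\md L_k(t),\qquad k\in I .
\end{equation}
Here $p_k+q_k=1$. The process $L_k$ is continuous, adapted and nondecreasing, and it increases only when $Z_k=0$. We set $L_k\equiv0$ unless $k,k+1\in I$.
\end{defn}

Throughout the paper we assume that, for some constants $\sigma_\pm$ and $\lambda\in(0,1)$,
\begin{equation}\label{eq:ass}
0<\sigma_-\le\sigma_k\le\sigma_+,\qquad 0\le q_k\le\lambda p_k\qquad\text{for all }k .
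\end{equation}
No periodicity or other regularity in $k$ is required. We write $\|\cdot\|_r$ for the $L^r$ norm. The letters $c,C$ denote positive constants that depend only on $\sigma_\pm$, $\lambda$ and the order $r$ of the moment involved. In particular, they do not depend on $N$.

For $v>0$, the \emph{Atlas model with speed $v$} on $\{1,\ldots,N\}$ or $\Z_{>0}$ is the system with
\begin{equation}\label{eq:atlas}
g_1=v\sum_{j\in I}\prod_{i=1}^{j-1}\frac{q_i}{p_i},\qquad g_k=0\quad(k\ge2).
\end{equation}
When $I=\Z$ there is no lowest particle, and we take all drifts to be zero.

\subsection{Main results}

We call a solution \emph{stationary} if its gaps and its time increments are jointly stationary. Brownian scaling changes the speed, so we state the first theorem for $v=1$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:ass}. Consider the finite or infinite Atlas model with speed $1$, or the driftless system on $\Z$. There is a stationary solution, with $\E(Y_k(t)-Y_k(0))=t$ for all $k$, which has the following properties. For ranks $m\le n$ and times $s,t\ge0$, put
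\[
a_{m,n}:=\E\big(Y_n(0)-Y_m(0)\big),\qquad W:=(n-m)^{1/3}+|t-s-a_{m,n}|^{1/2}.
\]

(a) For every $r\ge1$ and all $k$, we have $c\le\E Z_k(0)\le\|Z_k(0)\|_r\le C$.

(b) For every $r\ge1$,
\[
\big\|Y_n(t)-Y_m(s)-(t-s)-a_{m,n}\big\|_r\le CW .
\]

(c) If $W\ge C$, then $\Var\big(Y_n(t)-Y_m(s)\big)\ge cW^2$.
\end{thm}

For finite $I$ the stationary gap distribution is unique, so the theorem describes that distribution. For infinite $I$ the solution is a weak limit of finite stationary systems.

Along the \emph{characteristic} $t-s=a_{m,n}$, the fluctuations are of order $(n-m)^{1/3}$. They keep this order in a time window of width $(n-m)^{2/3}$, and are diffusive outside it. These are the two KPZ exponents. The second theorem treats the packed initial condition.

\begin{thm}\label{thm:packed}
Assume \eqref{eq:ass}. Let $I=\{1,\ldots,N\}$, let all drifts be zero, and let $Y_1(0)=\ldots=Y_N(0)=0$. Take $a_{1,n}$ from the Atlas model with speed $1$ and the same coefficients. Then for $2\le n\le N$, $t>0$ and $r\ge1$,
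\[
\big\|Y_n(t)-2\sqrt{a_{1,n}\,t}\,\big\|_r\le Ct^{1/2}n^{-1/6}.
\]
Moreover, $\Var Y_n(t)\ge ctn^{-1/3}$ whenever $n\ge C$.
\end{thm}

The stationary gaps of a finite system are independent exactly when the \emph{skew-symmetry condition} holds \cite{HW,KPS}. In our notation it reads
\begin{equation}\label{eq:skew}
p_k\sigma_k^2-q_k\sigma_{k+1}^2\ \text{ does not depend on }k .
\end{equation}

\begin{exm}
Let $\sigma_k=1$ and $p_k=p>1/2$. These are the point-interacting Brownian motions of Sasamoto and Spohn \cite{SS}, and \eqref{eq:skew} holds.
\end{exm}

\begin{exm}
Let $q_k=0$. The packed system is then Brownian last passage percolation with arbitrary row variances:
\[
Y_n(t)=\max_{0=t_0\le\ldots\le t_n=t}\ \sum_{k=1}^n\sigma_k\big(B_k(t_k)-B_k(t_{k-1})\big).
\]
For equal $\sigma_k$ this has the law of the top eigenvalue of a GUE matrix \cite{Bar,GTW}.
\end{exm}

\begin{exm}
Let $p_k=0.51$, and let $(\sigma_k)$ be any sequence of ones and twos. The quantity in \eqref{eq:skew} need not even have a constant sign. Both theorems apply, with constants that are uniform over all such sequences.
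\end{exm}

\subsection{Conjectures}
We determine the size of the fluctuations, but not their limiting law. We also do not treat general rank-based drifts, because the proof uses exact Brownian scaling. We expect the following.

\begin{conj}
Let the coefficients be periodic in $k$, with all $q_k>0$. Then $Y_n(t)$ in Theorem~\ref{thm:packed}, normalized to have mean zero and variance one, converges as $n\to\infty$ to the normalized GUE Tracy--Widom law.
\end{conj}

\begin{conj}
Stationary two-sided systems with periodic coefficients and periodic drifts $g_k$ have the same exponents as in Theorem~\ref{thm:main}, for a suitable characteristic.
\end{conj}

\subsection{Motivation and literature review}

Rank-based Brownian systems were proposed as models of equity markets in \cite{BFK}. Asymmetric collisions were introduced by Karatzas, Pal and Shkolnikov \cite{KPS}, who obtained such systems as limits of asymmetrically colliding random walks. Infinite systems and their stationary gap distributions were studied in \cite{PP,Sar,ST}. The gap process is also a Brownian model of queues in series with feedback \cite{HR,HW}.

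For totally asymmetric collisions and equal variances, exact formulas give a complete picture, including convergence to the directed landscape \cite{WFS,DOV}. For partial asymmetry and equal variances, Sasamoto and Spohn \cite{SS} found a Fredholm determinant formula and analyzed it formally. Banerjee, Budhiraja and Rudzis \cite{BBR} recently proved convergence to the KPZ equation for the two-sided system with equal variances and vanishing asymmetry. All these models satisfy \eqref{eq:skew}.

KPZ exponents can also be obtained by coupling. This method is due to Cator and Groeneboom \cite{CG}, and was developed in \cite{BCS,BS}. Landon, Noack and Sosoe \cite{LNS} extended it to a class of non-integrable interacting diffusions. In these works an explicit product stationary measure supplies the basic variance identity. Without such a measure the published results are much weaker. See \cite{Cha} for the conditional relation between the two exponents in first passage percolation, and \cite{BSS} for recent variance bounds there.

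Our substitute for the product measure is a Gaussian integration by parts along a translation symmetry. We take this idea from Gu and Quastel \cite{GQ}, who used it to reprove the invariance of Brownian motion for the KPZ equation. Gu, Quastel and Xian \cite{GQX} relate covariances to coalescence in the directed landscape, through an integration by parts in Brownian last passage percolation. The comparison of nearby speeds goes back to \cite{CG,BCS}. Our backward walks are randomized versions of the chains of collisions used in \cite{BBR}.

There are three further ingredients here. A change of variables makes the collisions one-sided, at the price of correlating the noise (Lemma~\ref{lem:com}). This correlation is harmonic for the backward walk, which reduces the integration by parts to a bounded term read off where two walks meet (Proposition~\ref{prop:ibp}). Finally, for partial asymmetry the walk is still random when the noise is given, and we control this randomness by a recursion over scales (Section~\ref{sec:b}).

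\subsection{A heuristic derivation of the exponents}

Trace the influence on the $n$th particle backward in time, from collision to collision. This gives a walk on the ranks. Let $\ell$ be the uncertainty in the time it needs to descend $d$ ranks, and let $f$ be the size of the fluctuations accumulated on the way.

The integration by parts shows that the time derivative of a covariance is bounded by the probability that two such walks meet. Walks that start more than $\ell$ apart in time rarely meet within $d$ ranks. Hence $f^2\lesssim\ell$.

By scaling, the mean displacement across $d$ ranks and time $t$, at speed $v$, is $vt+a/v$ with $a\asymp d$. Compare the speeds $1$ and $1\pm\delta$. A delay $\ell$ changes their difference by $\delta\ell$, and optimality of the walk forces $\delta\ell\lesssim\delta^2d+f$. The best choice of $\delta$ gives $\ell^2\lesssim fd$. Together, $\ell\lesssim d^{2/3}$ and $f\lesssim d^{1/3}$.

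\subsection{Organization}
Section~\ref{sec:finite} sets up finite systems and their backward walks. Section~\ref{sec:ibp} contains the integration by parts. Theorems~\ref{thm:main} and~\ref{thm:packed} are proved in Sections~\ref{sec:main} and~\ref{sec:packed}. Appendix~\ref{app} contains an estimate at random times and the proof of an approximation lemma.

\section{Finite Systems and Backward Walks}\label{sec:finite}

From now on $I=\{1,\ldots,N\}$, except in Section~\ref{sec:inf}. The Brownian motions are two-sided, with $B(0)=0$, and $\Theta_\tau B:=B(\tau+\cdot)-B(\tau)$ is the time shift.

The gap process is a reflected Brownian motion in an orthant. The $k$th column of its reflection matrix has entries $-q_k,1,-p_k$ in rows $k-1,k,k+1$. This matrix is of Harrison--Reiman type, and the first column of its inverse is strictly positive. The following known facts therefore apply.

\begin{prop}\label{prop:known}
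Consider \eqref{eq:sde} with the drifts \eqref{eq:atlas}, where $v\ge0$.

(i) \cite{HR} The solution exists and is unique. It depends continuously on the initial condition and on the path of $B$.

(ii) \cite{KW,Sar2} Let two solutions with speeds $v\le v'$ be driven by the same $B$, and let $Z(s)\ge Z'(s)$ coordinatewise. Then on $[s,\infty)$ we have $Z\ge Z'$, and $L'-L$ is nondecreasing.

(iii) \cite{HW,BL} For $v>0$ the gap process has a unique stationary distribution. It has all moments, and $Z(t)$ converges to it in law from every initial condition.
\end{prop}

\subsection{Centers of mass}
For $j\ge k$, let $w_k(j):=\theta_k\prod_{i=k}^{j-1}(q_i/p_i)$, where $\theta_k$ is chosen so that $\sum_{j=k}^Nw_k(j)=1$. Then
\begin{equation}\label{eq:theta}
1-\lambda\le\theta_k\le1,\qquad\theta_N=1,\qquad w_k(j)\le\lambda^{j-k},\qquad\frac{\theta_k}{\theta_{k-1}}=\theta_k+\frac{q_{k-1}}{p_{k-1}} .
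\end{equation}
Define the center of mass of the particles of rank at least $k$, and its driving noise:
\[
H_k:=\sum_{j\ge k}w_k(j)Y_j,\qquad\beta_k:=\sum_{j\ge k}w_k(j)\sigma_jB_j,\qquad\Lambda_k:=H_k-\beta_k .
\]
The particles are recovered from
\begin{equation}\label{eq:YH}
H_k=\theta_kY_k+(1-\theta_k)H_{k+1}.
\end{equation}
Let $\Sigma(j,k):=\E[\beta_j(1)\beta_k(1)]$ and $\varsigma_k:=\Sigma(k,k)$. We also regard $\Sigma$ as a bilinear form on signed measures on $I$. By \eqref{eq:ass} and \eqref{eq:theta},
\begin{equation}\label{eq:Sigma}
\varsigma_k\ge c,\qquad0\le\Sigma(j,k)\le C\lambda^{|j-k|}.
\end{equation}
Finally, let $P$ be the stochastic matrix on $I$ with $P(1,1)=1$ and
\[
P(k,k+1)=u_k:=p_{k-1}(1-\theta_k),\qquad P(k,k-1)=1-u_k\qquad(k\ge2).
\]

\begin{lemma}\label{lem:com}
We have $\md\Lambda_1=v\,\md t$. For $k\ge2$,
\begin{equation}\label{eq:z}
\md\Lambda_k=\theta_kp_{k-1}\,\md L_{k-1},\qquad z_k:=H_k-(PH)_k=\theta_kp_{k-1}Z_{k-1}.
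\end{equation}
Thus $z_k\ge0$, and $\Lambda_k$ is nondecreasing and increases only when $z_k=0$. Moreover,
\begin{equation}\label{eq:harm}
\sum_iP(j,i)\Sigma(i,k)=\Sigma(j,k)\qquad\text{whenever }j<k .
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge k$, the coefficient of $\md L_j$ in $\md H_k$ is $w_k(j+1)p_j-w_k(j)q_j=0$. This gives the formulas for $\md\Lambda_k$. By \eqref{eq:YH},
\[
H_k-H_{k-1}=\theta_{k-1}(H_k-Y_{k-1}),\qquad(1-\theta_k)(H_{k+1}-H_k)=\theta_k(H_k-Y_k).
\]
By \eqref{eq:theta}, $1-u_k=p_{k-1}\theta_k/\theta_{k-1}$. Substituting into $z_k=(1-u_k)(H_k-H_{k-1})-u_k(H_{k+1}-H_k)$ proves \eqref{eq:z}.

The same algebra gives $\beta_j-(P\beta)_j=\theta_jp_{j-1}(\sigma_jB_j-\sigma_{j-1}B_{j-1})$ for $j\ge2$. This is independent of $\beta_k$ when $k>j$, which proves \eqref{eq:harm}. The case $j=1$ is trivial.
\end{proof}

The proof also shows that $H_k-H_{k-1}$ is a nonnegative combination of gaps.

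\begin{lemma}\label{lem:chain}
Let $\nu_k$ be the number of steps that the Markov chain with kernel $P$ takes to reach $k$ from $n>k$. Then $\|\nu_k\|_r\le C(n-k)$.
\end{lemma}

\begin{proof}
We have $1-u_j\ge1-\lambda$ and $u_j/(1-u_j)=(1-\theta_j)\theta_{j-1}/\theta_j$. So the mean number of steps from $j$ to $j-1$ is
\[
\sum_{i\ge j}\frac1{1-u_i}\prod_{l=j}^{i-1}\frac{u_l}{1-u_l}\le\sum_{i\ge j}\frac{\lambda^{i-j}}{(1-\lambda)^2}\le C .
\]
Let $V(j)$ be the mean hitting time of $k$ from $j$, and let $(J_i)$ be the chain. Up to time $\nu_k$, the process $V(J_i)+i$ is a martingale with bounded increments, and $V(n)\le C(n-k)$. Azuma's inequality gives $\PP(\nu_k>i)\le e^{-ci}$ for $i\ge2V(n)$.
\end{proof}

\subsection{Stationary solutions}
We use Loynes' construction \cite{Loy}. For $v>0$, start the system at time $-R$ with all gaps equal to zero. By Proposition~\ref{prop:known}, as $R\to\infty$ the gaps increase to a stationary solution on $\R$. Let $H^v$ denote its centers of mass, normalized by $H^v_1(t)=vt+\beta_1(t)$. The gaps and the increments of $H^v$ are functions of $B$ that commute with the shifts $\Theta_\tau$. We write $H:=H^1$ and $A_k:=\E H_k(0)$, so that $A_1=0$.

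The process $H^v$ is equal to $v^{-1}H(v^2\,\cdot)$, where $H$ is computed from the Brownian motions $vB(\cdot/v^2)$. Consequently,
\begin{equation}\label{eq:mean}
\E H^v_k(t)=vt+A_k/v .
\end{equation}
We set $\tH^v_k(t):=H^v_k(t)-vt-A_k/v$ and $\tH:=\tH^1$. By Proposition~\ref{prop:known}(ii),
\begin{equation}\label{eq:mono}
H^v_k-H_k\ \text{ is nondecreasing in time when }v\ge1 .
\end{equation}

\subsection{Backward walks}
Consider the stationary solution $H$. Each $\Lambda_k$ is monotone and has stationary ergodic increments, so $\Lambda_k(t)/t\to1$ as $|t|\to\infty$. For $k\ge2$, we may therefore define the finite times
\[
\phi^+_k(t):=\sup\{s\le t:z_k(s)=0\},\qquad\phi^-_k(t):=\inf\{s\le t:\Lambda_k(s)=\Lambda_k(t)\}.
\]
Both are nondecreasing in $t$. The first is right-continuous and the second is left-continuous. For either choice of sign,
\begin{equation}\label{eq:phi}
\Lambda_k(\phi^\pm_k(t))=\Lambda_k(t),\qquad z_k(\phi^\pm_k(t))=0 .
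\end{equation}

\begin{defn}
Let $J_0=n,J_1,\ldots$ be a Markov chain with kernel $P$, independent of $B$. The two \emph{backward walks} of $H$ from $(n,t)$ are the sequences $(J_i,S^\pm_i)$, where $S^\pm_0=t$ and $S^\pm_{i+1}=\phi^\pm_{J_i}(S^\pm_i)$ until $J$ reaches $1$. For $k\le n$, the \emph{arrival time} at rank $k$ is $T^\pm_k:=S^\pm_{\nu_k}$.
\end{defn}

We drop the sign in statements that hold for both walks. Keeping both spares us any analysis of triple collisions. We write $\PP^B$ and $\E^B$ for conditioning on $B$. Norms are always taken over all the randomness.

\begin{lemma}\label{lem:super}
Let $k<n$, and let $G_k,\ldots,G_N$ be continuous processes determined by $B$. Suppose that, for all $j>k$, the process $G_j-\beta_j$ is nondecreasing and $G_j\ge(PG)_j$. Then $(G-H)_{J_i}(S_i)$, stopped at $\nu_k$, is a $\PP^B$-supermartingale.
\end{lemma}

\begin{proof}
Let $D=G-H$ and $j>k$. By \eqref{eq:phi}, $D_j(t)\ge D_j(\phi_j(t))\ge(PD)_j(\phi_j(t))$.
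\end{proof}

Lemma~\ref{lem:crude} below shows that $\E^B|T_k|<\infty$. Hence optional stopping applies whenever $G$ grows at most linearly, and in particular when $G$ is another stationary solution.

\section{An Integration by Parts Formula}\label{sec:ibp}

To differentiate with respect to the noise, we soften the collisions. For $0<\eps\le1/2$, let $\varphi_\eps(z):=\max(-z/\eps,-\eps z)$ and consider
\begin{equation}\label{eq:soft}
H^\eps_1=H_1,\qquad\md H^\eps_k=\md\beta_k+\varphi_\eps(z^\eps_k)\,\md t,\quad z^\eps_k:=H^\eps_k-(PH^\eps)_k\qquad(k\ge2).
\end{equation}
Put $\rho_k(s)=1/\eps$ if $z^\eps_k(s)<0$, and $\rho_k(s)=\eps$ otherwise.

Given $B$, the \emph{soft walk} from $x=(n,t)$ is the Markov chain $J(s)$, $s\le t$, that starts from $n$ and runs backward in time. It jumps from $k\ge2$ at rate $\rho_k(s)$ according to $P$, and it is absorbed at $1$. Let $\CL_s$ be its generator and $T^\eps_k$ its arrival time at $k$. Let $\alpha^x_s$ be the $\PP^B$-law of $J(s)$, with $\alpha^x_s:=0$ for $s>t$. Thus $-\partial_s\alpha^x_s=\alpha^x_s\CL_s$ for $s<t$. We abbreviate $H^\eps_x:=H^\eps_n(t)$.

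\begin{lemma}\label{lem:approx}
The system \eqref{eq:soft} has a solution on $\R$ for which $H^\eps-H_1$ is a function of $B$ commuting with the shifts. It has the following properties.

(i) As $\eps\downarrow0$, we have $H^\eps_x\to H_x$ in every $L^r$.

(ii) For all $x,x'$, the variable $H^\eps_x-H^\eps_{x'}$ belongs to the Malliavin--Sobolev space $\mathbb D^{1,2}$. Its derivative with respect to $\md B_j(s)$ is $\sigma_j\sum_{k\le j}(\alpha^x_s-\alpha^{x'}_s)(k)\,w_k(j)$. For fixed $\eps$ and $N$, the total variation $|\alpha_s^x-\delta_1|$ has a deterministic bound that decays exponentially as $s\to-\infty$.

(iii) For walks started from the same point, and all $a\in\R$ and $h>0$,
\[
\limsup_{\eps\downarrow0}\PP(|T^\eps_k+a|\ge h)\le\sum_\pm\PP(|T^\pm_k+a|\ge h).
\]
\end{lemma}

The proof is in Appendix~\ref{app}. For $x=(m,t)$ and $y=(n,\tau)$ with $t\ne\tau$, define
\begin{equation}\label{eq:Omega}
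\Omega(x,y):=\Sigma(\alpha^x_\tau,\delta_n)+\int_{-\infty}^{t\wedge\tau}\Sigma(\alpha^x_s,\alpha^y_s\CL_s)\,\md s .
\end{equation}
Let $J$ and $J'$ be soft walks from $x$ and $y$, independent given $B$. Let $M$ be the rank at which they first meet, and let $\Sigma_0:=\Sigma(J(t\wedge\tau),J'(t\wedge\tau))$. Let $\mathcal O$ be the event that the walk with the later starting time is strictly above the other one at time $t\wedge\tau$. Set
\[
\kappa(x,y):=\E^B\big[\varsigma_M-2\cdot1_{\mathcal O}\,(\varsigma_M-\Sigma_0)\big].
\]
This is symmetric in $x$ and $y$, and $|\kappa|\le C$.

\begin{prop}\label{prop:ibp}
Let $X=H^\eps_x-H^\eps_{x'}$, and let $\Psi$ be a polynomial. For all $n$ and $a<b$,
\begin{multline}\label{eq:ibp}
\E\big[\Psi(X)\big(H^\eps_n(b)-H^\eps_n(a)-(b-a)\big)\big]\\
=\E\Big[\Psi'(X)\int_a^b\big(\Omega(x,(n,\tau))-\Omega(x',(n,\tau))\big)\,\md\tau\Big].
\end{multline}
Moreover, for $x=(m,t)$ and $y=(n,\tau)$,
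\begin{equation}\label{eq:meet}
\Omega(x,y)=\tfrac12\varsigma_1+\tfrac12\sign(t-\tau)\,\kappa(x,y).
\end{equation}
\end{prop}

\begin{proof}
{\it Step 1.} Write $\nabla_s$ for the Malliavin derivative \cite{Nua}. Let $U,V\in\mathbb D^{1,2}$ and $\bar V:=\int_a^bV\circ\Theta_\tau\,\md\tau$. Suppose that $s\mapsto\nabla_s\bar V$ is absolutely continuous, with $\E\int|\partial_s\nabla_s\bar V|^2\md s<\infty$. We claim that
\begin{equation}\label{eq:chaos}
\E\big[U\,(V\circ\Theta_b-V\circ\Theta_a)\big]=-\E\int_\R\nabla_sU\cdot\partial_s\nabla_s\bar V\,\md s .
\end{equation}
Let $f_j$ and $\bar f_j$ be the symmetric kernels of $U$ and $\bar V$ in the $j$th Wiener chaos. By hypothesis, $\partial_1\bar f_j\in L^2$. The shift $\Theta_\tau$ translates all $j$ time variables of a kernel by $\tau$. So the kernel of $V\circ\Theta_b-V\circ\Theta_a$ is $-(\partial_1+\ldots+\partial_j)\bar f_j$. By symmetry, both sides of \eqref{eq:chaos} are equal to $-\sum_jj\cdot j!\,\langle f_j,\partial_1\bar f_j\rangle$.

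\smallskip
{\it Step 2.} Take $U=\Psi(X)$ and $V=H^\eps_n(0)-H_1(0)$. In the coordinates of Lemma~\ref{lem:approx}(ii), derivatives are signed measures on $I$, and their scalar product is $\Sigma$. The derivative of $\bar V$ is $\int_a^b(\alpha_s^{(n,\tau)}-\delta_1)1_{s\le\tau}\,\md\tau$. It is Lipschitz in $s$, and applying $-\partial_s$ gives
\[
1_{[a,b]}(s)(\delta_n-\delta_1)+\int_a^b\alpha^{(n,\tau)}_s\CL_s\,\md\tau ,
\]
which decays exponentially. So \eqref{eq:chaos} applies. Add to it the ordinary Gaussian integration by parts formula for $\E[U(\beta_1(b)-\beta_1(a))]$. This cancels the term $-1_{[a,b]}\delta_1$ and yields \eqref{eq:ibp}.

\smallskip
{\it Step 3.} The integrand in \eqref{eq:Omega} is $\E^B[(\CL'_s\Sigma)(J(s),J'(s))]$. Here $\CL'_s$ acts on the second variable, and we let $\CL_s$ act on the first. The walks have nearest-neighbor jumps, which are never simultaneous, so they cannot cross without meeting. We split the integral at the meeting time.

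If $J'<J$ before the meeting, then $\CL'\Sigma=0$ there, by \eqref{eq:harm}. If $J'>J$, then $\CL\Sigma=0$, so $\CL'\Sigma=(\CL+\CL')\Sigma$. By Dynkin's formula, the part before the meeting is therefore
\[
\E^B\big[1\{J'>J\text{ at time }t\wedge\tau\}\,(\varsigma_M-\Sigma_0)\big].
\]
After the meeting the two walks are exchangeable, so $\CL'$ may be replaced by $\frac12(\CL+\CL')$. Both walks end at rank $1$, so this part is $\frac12\E^B[\varsigma_1-\varsigma_M]$.

If $\tau>t$, the first term of \eqref{eq:Omega} vanishes, and \eqref{eq:meet} follows. If $\tau<t$, that term is $\E^B\Sigma_0$. Since $\varsigma_M=\Sigma_0$ when $J(\tau)=J'(\tau)$,
\[
\Sigma_0+1\{J'(\tau)>J(\tau)\}(\varsigma_M-\Sigma_0)=\varsigma_M-1_{\mathcal O}(\varsigma_M-\Sigma_0),
\]
and \eqref{eq:meet} follows again.
\end{proof}

The first consequence is that time increments are at most diffusive, uniformly in the rank.

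\begin{lemma}\label{lem:diff}
For all $n$, $s$, $t$ and $r$, we have $\|\tH_n(t)-\tH_n(s)\|_r\le C|t-s|^{1/2}$.
\end{lemma}

\begin{proof}
Let $t>0$ and $X=H^\eps_n(t)-H^\eps_n(0)-t$. Proposition~\ref{prop:ibp} gives
\begin{equation}\label{eq:stein}
\E[X\Psi(X)]=\E[\Gamma\Psi'(X)],\qquad\Gamma:=\frac12\int_0^t\big(\kappa((n,t),(n,\tau))+\kappa((n,0),(n,\tau))\big)\md\tau .
\end{equation}
Since $|\Gamma|\le Ct$, we get $\E X^r\le C(r-1)t\,\E X^{r-2}$ for even $r$. Let $\eps\downarrow0$ and use stationarity.
\end{proof}

The second consequence bounds the fluctuations along a characteristic by those of the arrival times.

\begin{lemma}\label{lem:var}
Let $r\ge2$ be even. For the backward walks from $(n,0)$,
\[
\|\tH_n(0)-\tH_1(-A_n)\|_r^2\le C\sum_\pm\sum_{j=1}^n\lambda^j\,\|T^\pm_j+A_n\|_r .
\]
\end{lemma}

\begin{proof}
Write $a=A_n$. For $\tau>0$, set
\[
x=(n,0),\quad x'=(1,-a),\quad y=(n,\tau),\quad y'=(1,\tau-a).
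\]
Let $X^\eps=H^\eps_x-H^\eps_{x'}-2a$. Apply \eqref{eq:ibp} at rank $n$ on $[0,R]$ and at rank $1$ on $[-a,R-a]$, and subtract:
\begin{equation}\label{eq:XR}
\E\big[(X^\eps)^{r-1}(X^\eps\circ\Theta_R-X^\eps)\big]=(r-1)\,\E\Big[(X^\eps)^{r-2}\int_0^R\Delta(\tau)\,\md\tau\Big],
\end{equation}
where $\Delta(\tau):=\Omega(x,y)-\Omega(x',y)-\Omega(x,y')+\Omega(x',y')$.

Let $J,J'$ be conditionally independent soft walks from $x,y$, and let $T,T'$ be their arrival times at rank $1$. Directly from \eqref{eq:Omega} and \eqref{eq:Sigma}, we have $\Omega(x',y')=0$ and
\begin{align*}
|\Omega(x',y)|&=|\varsigma_1-\E^B\Sigma(1,J'(-a))|\le C\,\PP^B(T'\le-a),\\
|\Omega(x,y')|&=\Sigma(\alpha^x_{\tau-a},\delta_1)\le C\sum_{j=1}^n\lambda^j\,\PP^B(T^\eps_j\ge\tau-a).
\end{align*}
In the last sum, the term $j=n$ also accounts for the ranks above $n$.

By \eqref{eq:meet}, $|\Omega(x,y)|\le C\,\PP^B(\{M>1\}\cup\mathcal O)$. Exchangeability after the meeting gives $\PP^B(M>1)\le2\PP^B(T'\le T)$. On $\mathcal O\cap\{M=1\}$ the walk $J'$ stays above $J$ until both are absorbed, so $T'\le T$ there too. Thus
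\[
|\Omega(x,y)|\le C\,\PP^B(T\ge\tau/2-a)+C\,\PP^B(T'\le\tau/2-a).
\]
The variable $T'-\tau$ has the law of $T$, and $\|\PP^B(\mathcal A)\|_{r/2}\le\PP(\mathcal A)^{2/r}$ for every event $\mathcal A$. Hence
\[
\|\Delta(\tau)\|_{r/2}\le C\sum_{j=1}^n\lambda^j\,\PP(|T^\eps_j+a|\ge\tau/2)^{2/r}.
\]

Apply H\"older's inequality in \eqref{eq:XR}, and let $\eps\downarrow0$ using Lemma~\ref{lem:approx}. Markov's inequality gives $\int_0^\infty\PP(|\xi|\ge\tau/2)^{2/r}\md\tau\le4\|\xi\|_r$ for any random variable $\xi$. So $X:=\tH_n(0)-\tH_1(-a)$ satisfies
\[
\big|\E X^r-\E[X^{r-1}\,(X\circ\Theta_R)]\big|\le C\|X\|_r^{r-2}\sum_\pm\sum_{j=1}^n\lambda^j\|T^\pm_j+a\|_r .
\]
The shift is mixing and $\E X=0$, so the second expectation tends to zero as $R\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We call a continuous process $b$ on $\R$ \emph{diffusive} if $\|b(t)-b(s)\|_r\le C|t-s|^{1/2}$ for every $r$. By Lemma~\ref{lem:diff}, the processes $\tH_k$, $z_k$ and $\Lambda_k(t)-t$ are diffusive. By scaling, so is $\tH^v_k$ for $v\in[1/2,2]$. Lemma~\ref{lem:random} shows that a diffusive process satisfies
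\begin{equation}\label{eq:random}
\|b(s+\xi)-b(s)\|_r\le C\|\xi\|_r^{1/2}
\end{equation}
for every random variable $\xi$, however it depends on $b$.

\subsection{Proof of Part~(a)}

\begin{lemma}\label{lem:crude}
For the walks from $(n,0)$ and $k<n$, we have $\|T_k\|_r\le C(n-k)^3$.
\end{lemma}

\begin{proof}
Let $\Xi_j:=\sup_s|\Lambda_j(s)-\Lambda_j(0)-s|/(1+|s|)^{2/3}$. By Lemma~\ref{lem:random}, $\|\Xi_j\|_{3r}\le C$. The process $\Lambda_{J_i}$ is constant on $[S_{i+1},S_i]$, so
\[
S_i-S_{i+1}\le2\,\Xi_{J_i}(1+|T_k|)^{2/3}\qquad(i<\nu_k).
\]
Summing gives $1+|T_k|\le(1+2\sum_{i<\nu_k}\Xi_{J_i})^3$. Since $J$ is independent of $B$, the last sum has $L^{3r}$ norm at most $C\|\nu_k\|_{3r}$. Now apply Lemma~\ref{lem:chain}.
\end{proof}

In particular $\|\phi_k(0)\|_r\le C$. Since $z_k(\phi_k(0))=0$, the estimate \eqref{eq:random} gives $\|z_k(0)\|_r\le C$.

For the lower bound, note that $z_k(h)-z_k(0)$ is a centered Gaussian variable of variance at least $ch$, plus the increment of $\Lambda_k-(P\Lambda)_k$. This increment has $L^1$ norm at most $2h$. Hence $2\E z_k(0)\ge c\sqrt h-2h$, which is a positive constant for a suitable $h$. By \eqref{eq:z}, this proves Part~(a).

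Together with \eqref{eq:theta} and $H_k-H_{k-1}=\theta_{k-1}(H_k-Y_{k-1})$, Part~(a) yields
\begin{equation}\label{eq:close}
\|H_k(t)-Y_k(t)\|_r\le C,\qquad|a_{m,n}-(A_n-A_m)|\le C,\qquad c\le A_k-A_{k-1}\le C .
\end{equation}

\subsection{Proof of Part~(b)}\label{sec:b}

Fix an even $r\ge8$. For integers $d\ge1$, define
\[
\ell(d):=1\vee\sup\|T^\pm_k+A_n-A_k\|_r .
\]
The supremum is over all finite systems satisfying \eqref{eq:ass} with the given $\sigma_\pm$ and $\lambda$, all ranks with $0\le n-k\le d$, and both walks from $(n,0)$. It is finite by Lemma~\ref{lem:crude} and \eqref{eq:close}.

\medskip
{\it Step 1.} We show that, for $k\le n\le k+d$ and all $s,t$,
\begin{equation}\label{eq:step1}
\|\tH_n(t)-\tH_k(s)\|_r\le C\big(\ell(d)+|t-s-(A_n-A_k)|\big)^{1/2}.
\end{equation}
By Lemma~\ref{lem:diff} we may assume $k<n$. Remove the particles below rank $k$. Let $G$ denote the centers of mass of the stationary Atlas model with speed $1$ on the ranks $k,\ldots,N$. It is driven by the same Brownian motions, and $G_k(t)=t+\beta_k(t)$. This system has the same $\beta_j$ for $j\ge k$ and the same $P(j,\cdot)$ for $j>k$. After relabeling, it is one of the systems in the definition of $\ell$.

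Put $a=A_n-A_k$, $a'=\E G_n(0)$ and $b=H_k-G_k$. The process $b(t)=\Lambda_k(t)-t$ is diffusive and has constant mean $A_k$. Let $T$ and $T'$ be the arrival times at rank $k$ of backward walks of $H$ and of $G$ from $(n,0)$. Apply Lemma~\ref{lem:super} twice, exchanging the roles of $G$ and $H$:
\[
\E^Bb(T')\le H_n(0)-G_n(0)\le\E^Bb(T).
\]
By \eqref{eq:random}, the left and right sides are within $C\ell(d)^{1/2}$ of $b(-a')$ and $b(-a)$ in $L^r$, respectively. Taking expectations gives $|a-a'|\le C\ell(d)^{1/2}$. Since $b$ is diffusive and $\ell(d)\ge1$, it follows that
\[
\|H_n(0)-G_n(0)-b(-a')\|_r\le C\ell(d)^{1/2}.
\]

For the walks of $G$, the arrival time at rank $j$ satisfies $\|T'_j+a'\|_r\le\ell(d)+C(j-k)$. So Lemma~\ref{lem:var}, applied to $G$, gives
\[
\|G_n(0)-G_k(-a')-2a'\|_r\le C\ell(d)^{1/2}.
\]
Add the last two estimates and center. We obtain $\|\tH_n(0)-\tH_k(-a')\|_r\le C\ell(d)^{1/2}$. Stationarity and Lemma~\ref{lem:diff} now give \eqref{eq:step1}.

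\medskip
{\it Step 2.} Let $K\ge2$ be an integer, to be chosen later. The constants $C$ do not depend on $K$. Consider a walk from $(n,0)$ and a rank $k$ with $0\le n-k\le d$. Choose ranks $n=k_0\ge k_1\ge\ldots\ge k_K=k$ with $k_i-k_{i+1}\le\lceil d/K\rceil$. Set
\[
s_i:=A_{k_i}-A_n,\qquad\xi_i:=T_{k_i}-s_i .
\]
Then $\xi_0=0$ and $\|\xi_i\|_r\le\ell(d)$. Let $\mathcal G_i$ be generated by $B$ and by the walk up to its arrival at $k_i$. In this step we bound the drift of $(\xi_i)$.

Let $\delta=\frac12d^{-1/3}$, $v=1\pm\delta$ and $D=H^v-H$. By \eqref{eq:mean},
\[
D_j(s)=(v-1)(s-A_j/v)+\tH^v_j(s)-\tH_j(s).
\]
Therefore $D_{k_i}(T_{k_i})-D_n(0)=(v-1)\xi_i+\eta_i$, where
\[
\eta_i:=\frac{(v-1)^2}v\,s_i+\big(\tH^v_{k_i}(s_i+\xi_i)-\tH^v_n(0)\big)-\big(\tH_{k_i}(s_i+\xi_i)-\tH_n(0)\big).
\]
Use \eqref{eq:random} to remove $\xi_i$. Then use \eqref{eq:step1}, and its rescaled version for $H^v$, in which $A_n-A_k$ is replaced by $(A_n-A_k)/v^2$. Since $|s_i|\le Cd$, we get
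\[
\|\eta_i\|_r\le C\big(\delta^2d+\ell(d)^{1/2}+(\delta d)^{1/2}\big)\le C\big(d^{1/3}+\ell(d)^{1/2}\big).
\]
By Lemma~\ref{lem:super}, $D_{k_i}(T_{k_i})$ is a $(\mathcal G_i)$-supermartingale. That is,
\[
(v-1)\,\E[\xi_{i+1}-\xi_i\mid\mathcal G_i]\le\E[\eta_i-\eta_{i+1}\mid\mathcal G_i].
\]
The two values of $v$ give bounds in the two directions, and so
\begin{equation}\label{eq:drift}
\big\|\E[\xi_{i+1}-\xi_i\mid\mathcal G_i]\big\|_r\le C\big(d^{2/3}+d^{1/3}\ell(d)^{1/2}\big).
\end{equation}

\medskip
{\it Step 3.} We next bound the increments of $(\xi_i)$. The walk enters each block of ranks at a random time, which depends on the noise in that block. We handle this by monotonicity.

Keep the sequence of ranks visited between $k_i$ and $k_{i+1}$, but start it from $(k_i,t)$. Let $\Phi(t)$ be the resulting arrival time at $k_{i+1}$, and put $\zeta(t):=\Phi(t)-t+A_{k_i}-A_{k_{i+1}}$. Then $\xi_{i+1}-\xi_i=\zeta(s_i+\xi_i)$. For deterministic $t$, the law of $\zeta(t)$ does not depend on $t$, and $\|\zeta(t)\|_r\le\ell(\lceil d/K\rceil)$.

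The map $\Phi$ is a composition of nondecreasing maps. Hence, if $|\xi_i|\le Kx$ and $|\zeta(s_i+jx)|\le x$ for all integers $|j|\le K$, then $|\zeta(s_i+\xi_i)|\le2x$. So for every $x>0$,
\[
\PP(|\xi_{i+1}-\xi_i|>2x)\le\PP(|\xi_i|>Kx)+(2K+1)\,\PP(|\zeta(0)|>x).
\]
Integrating against $rx^{r-1}\md x$ gives
\begin{equation}\label{eq:incr}
\|\xi_{i+1}-\xi_i\|_r\le\frac2K\,\ell(d)+2(2K+1)^{1/r}\,\ell(\lceil d/K\rceil).
\end{equation}

\medskip
{\it Step 4.} Split $\xi_K$ into its martingale part and its drift. By Burkholder's inequality, the martingale part has norm at most $CK^{1/2}\max_i\|\xi_{i+1}-\xi_i\|_r$. Insert \eqref{eq:drift} and \eqref{eq:incr}, recall that $r\ge8$, and take the supremum that defines $\ell(d)$:
\[
\ell(d)\le CK^{-1/2}\ell(d)+CK^{5/8}\ell(\lceil d/K\rceil)+CK\big(d^{2/3}+d^{1/3}\ell(d)^{1/2}\big).
\]
For large $K$, the first term is at most $\ell(d)/4$. The last one is at most $\ell(d)/4+CK^2d^{2/3}$. Since $5/8<2/3$, we can fix $K$ so that
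\[
\ell(d)\le\tfrac12K^{2/3}\,\ell(\lceil d/K\rceil)+CK^2d^{2/3}.
\]
Thus $\ell(K^j)K^{-2j/3}$ is bounded in $j$. As $\ell$ is nondecreasing,
\begin{equation}\label{eq:ell}
\ell(d)\le Cd^{2/3}.
\end{equation}
By \eqref{eq:step1}, for all $m\le n$ and every $r$,
\begin{equation}\label{eq:upper}
\|\tH_n(t)-\tH_m(s)\|_r\le C\big((n-m)^{1/3}+|t-s-(A_n-A_m)|^{1/2}\big).
\end{equation}
For $m<n$, Part~(b) now follows from \eqref{eq:close}. For $m=n$, it follows from Lemma~\ref{lem:diff} and \eqref{eq:YH}.

\subsection{Proof of Part~(c)}
Write $\Delta^v_k[s,t]:=\tH^v_k(t)-\tH^v_k(s)$, and omit $v$ when $v=1$.

\medskip
{\it Step 1.} We show that
\begin{equation}\label{eq:difflow}
\|\Delta_n[0,t]\|_1\ge c\sqrt t\qquad\text{for }t\ge C .
\end{equation}
By \eqref{eq:stein} and stationarity,
\[
\Var\big(H^\eps_n(t)-H^\eps_n(0)\big)=\int_0^t\E\,\kappa\big((n,0),(n,-\tau)\big)\,\md\tau .
\]
By \eqref{eq:Sigma}, the integrand is at least $c-C\,\PP(J(-\tau)>n)$, where $J$ is the soft walk from $(n,0)$. This probability vanishes if $n=N$, so let $n<N$.

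Fix an integer $j\ge1$, and put $k=\max(n-j,1)$. If $J(-\tau)>n$, then either $T^\eps_k\le-\tau$, or the walk reaches $n+1$ after visiting $k$. The second event is impossible if $k=1$. Otherwise, since $\Sigma(\cdot,n+1)$ is nonnegative and harmonic below $n+1$, it has probability at most $\Sigma(k,n+1)/\varsigma_{n+1}\le C\lambda^j$. Lemmas~\ref{lem:approx}(iii) and~\ref{lem:crude} give
\[
\limsup_{\eps\downarrow0}\PP(J(-\tau)>n)\le C\lambda^j+Cj^3/\tau .
\]
Choose $j$ large. Then for all $\tau\ge C$, the lower limit of the integrand is at least a positive constant. The integrand is bounded, so Fatou's lemma gives $\|\Delta_n[0,t]\|_2^2\ge ct$ for $t\ge C$. Now \eqref{eq:difflow} follows from H\"older's inequality and Lemma~\ref{lem:diff} with $r=4$.

\medskip
{\it Step 2.} Second differences obey the same bound. Let $\omega:=\|\Delta_m[h,2h]-\Delta_m[0,h]\|_1$, where $h\ge C$. By stationarity, $\|\Delta_m[jh,(j+1)h]-\Delta_m[0,h]\|_1\le j\omega$. Summing over $0\le j<K$, we find
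\[
cK\sqrt h\le K\|\Delta_m[0,h]\|_1\le\|\Delta_m[0,Kh]\|_1+K^2\omega\le C\sqrt{Kh}+K^2\omega .
\]
Taking $K$ to be a large constant gives
\begin{equation}\label{eq:second}
\|\Delta_m[h,2h]-\Delta_m[0,h]\|_1\ge c\sqrt h\qquad\text{for }h\ge C .
\end{equation}

\medskip
{\it Step 3.} Let $t>0$ and $f:=\|\tH_n(t)-\tH_m(0)\|_1$. Given $0<h\le t/2$, define $v$ by $t/v^2=t-h$, so that $1\le v\le1+h/t$. By stationarity and scaling, for every $s$,
\[
\|\tH_n(s+t)-\tH_m(s)\|_1=f,\qquad\|\tH^v_n(s+t-h)-\tH^v_m(s)\|_1=f/v .
\]
By \eqref{eq:mono}, $\|\Delta^v_k[s,s+h]-\Delta_k[s,s+h]\|_1\le2(v-1)h\le2h^2/t$ for all $k$ and $s$. Now compare consecutive terms in the list
\[
\Delta_m[0,h],\quad\Delta_n[t,t+h],\quad\Delta^v_n[t,t+h],\quad\Delta^v_m[h,2h],\quad\Delta_m[h,2h].
\]
With \eqref{eq:second}, this gives $c\sqrt h\le4f+4h^2/t$ for $h\ge C$. Let $h$ be a small constant multiple of $t^{2/3}$. We conclude that
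\begin{equation}\label{eq:cube}
\|\tH_n(t)-\tH_m(0)\|_1\ge ct^{1/3}\qquad\text{for }t\ge C .
\end{equation}

\medskip
{\it Step 4.} By stationarity we may take $s=0$ and $t\in\R$. Let $d=n-m$ and $a=A_n-A_m$, so that $cd\le a\le Cd$. Let $C_1$ be a large constant. If $|t-a|\ge C_1(d^{2/3}+1)$, then \eqref{eq:difflow} and \eqref{eq:upper} give
\[
\|\tH_n(t)-\tH_m(0)\|_1\ge c|t-a|^{1/2}-Cd^{1/3}\ge cW .
\]
In the opposite case, if $W$ is large, then $d$ is large, $t\ge a/2$ and $W\le Cd^{1/3}$. So \eqref{eq:cube} gives the same bound. By \eqref{eq:close}, replacing $H$ by $Y$ costs at most a constant. Hence, for general $s$ and $t$,
\begin{equation}\label{eq:L1}
\big\|Y_n(t)-Y_m(s)-(t-s)-a_{m,n}\big\|_1\ge cW\qquad\text{when }W\ge C,
\end{equation}
which implies Part~(c).

\subsection{Infinite systems}\label{sec:inf}
For $I=\Z_{>0}$, take the stationary Atlas models with speed $1$ on $\{1,\ldots,N\}$. For $I=\Z$, take them on $\{-N,\ldots,N\}$. Translate each so that $Y_1(0)=0$ and $L_k(0)=0$.

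By Part~(a), Lemma~\ref{lem:diff}, \eqref{eq:YH} and \eqref{eq:z}, the triples $(Y_k,L_k,B_k)$ are tight for locally uniform convergence. Take a subsequential limit in law as $N\to\infty$, jointly over all $k$. The limit satisfies \eqref{eq:sde}, with no drift when $I=\Z$. It also satisfies $Z_k\ge0$ and $\int Z_k\,\md L_k=0$. The future increments of $B$ remain independent of the past, and stationarity is preserved. All moments are bounded uniformly in $N$, so the means $a_{m,n}$ converge and Parts (a)--(c) pass to the limit. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{rmk}
The stationary gaps of the Atlas model obey a central limit theorem with an explicit ratio of variance to mean. By \eqref{eq:upper} and \eqref{eq:close}, the variable $Z_1(0)+\ldots+Z_{n-1}(0)-a_{1,n}$ is within $Cn^{1/3}$ of $\beta_1(-a_{1,n})$ in $L^r$. The latter is Gaussian, with variance $a_{1,n}\sum_jw_1(j)^2\sigma_j^2$.
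\end{rmk}

\section{Proof of Theorem~\ref{thm:packed}}\label{sec:packed}

In this section $Y$ is the packed driftless system, and $F$ denotes its centers of mass. We couple it with the stationary solutions $H^v$ through the same $B$. For $t\ge0$, put $D^v:=H^v-F$ and $D:=D^1$.

\subsection{Proof of the upper bound}

{\it Step 1.} Let $F^v$ denote the centers of mass of the Atlas model with speed $v$, started with all particles at the origin. Then $F^v_1=H^v_1$. By Proposition~\ref{prop:known}(ii), the process $H^v-F^v$ is nonnegative and nonincreasing, while $F^v-F$ is nonnegative and nondecreasing. Therefore $D\ge0$, and for $0\le s_1\le s_2$,
\begin{equation}\label{eq:TV}
\sup_{[s_1,s_2]}D_k\le D_k(s_1)+D_k(s_2),\qquad\int_{s_1}^{s_2}|\md D_k|\le D_k(s_1)+D_k(s_2).
\end{equation}

Let $k\ge2$ and $|s-A_k|\le A_k/2$, and put $v=\sqrt{A_k/s}$. By \eqref{eq:mean},
\begin{equation}\label{eq:shift}
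D_k(s)=D^v_k(s)+\big(\sqrt s-\sqrt{A_k}\big)^2+\big(\tH_k(s)-\tH^v_k(s)\big).
\end{equation}
By scaling, the first term on the right has the law of $v^{-1}D_k(A_k)$, and $v^{-1}\le2$. The second term is at most $(s-A_k)^2/A_k$. Since $\tH_1(0)=0$, the bound \eqref{eq:upper} shows that every $L^r$ norm of the third term is at most $C(k^{1/3}+|s-A_k|^{1/2})$.

\medskip
{\it Step 2.} Fix $r\ge1$, and let $e_n:=\|D_n(A_n)\|_r$. We claim that, for integers $n>K\ge2$,
\begin{equation}\label{eq:rec}
e_n\le16\,e_k+C_Kn^{1/3},\qquad k:=\lceil n/K\rceil ,
\end{equation}
where $C_K$ may also depend on $K$.

Run a backward walk of $H$ from $(n,A_n)$. Stop it at the first index $i$ such that $J_i=k$ or $S_{i+1}<0$, and let $U$ be the value of $D_{J_i}(S_i)$ there. The proof of Lemma~\ref{lem:super}, with $G=F$, shows that the stopped sequence is a bounded $\PP^B$-submartingale. Hence $e_n\le\|U\|_r$.

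If $T_k\ge0$, then $U=D_k(T_k)$. Otherwise, at the stopping index, $\Lambda_{J_i}$ is constant on $[0,S_i]$. In that case $U\le D_{J_i}(0)\le H_{J^*}(0)$, where $J^*:=\max_{i\le\nu_k}J_i$. Since $F_k\ge\beta_k$, we also have $D_k\le\Lambda_k$. So in both cases \eqref{eq:TV} gives
\[
U\le H_{J^*}(0)+\Lambda_k(0)+\Lambda_k(A_n).
\]
The rank $J^*\le n+\nu_k$ is independent of $B$, and therefore $\|U\|_{2r}\le Cn$.

Let $\xi:=T_k-A_k$. By \eqref{eq:ell}, $\|\xi\|_{6r}\le Cn^{2/3}$. So the event $\{|\xi|>A_k/2\}$ has probability at most $C_Kn^{-2r}$. By the Cauchy--Schwarz inequality, it contributes at most $C_K$ to $\|U\|_r$.

It remains to bound $U':=D_k(T_k)1\{|\xi|\le A_k/2\}$. For $x\ge n^{1/3}$, set $h=\min(\sqrt{xA_k},A_k/2)$. By \eqref{eq:TV},
\[
\PP(U'>8x)\le\PP\big(|\xi|>\sqrt{xA_k}\,\big)+\sum_\pm\PP\big(D_k(A_k\pm h)>4x\big).
\]
Apply \eqref{eq:shift} at $s=A_k\pm h$. Its second term is at most $x$, and its third term has $L^{4r}$ norm at most $Cx(n^{1/3}/x)^{3/4}$. Markov's inequality with exponent $4r$ yields
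\[
\PP(U'>8x)\le2\,\PP(D_k(A_k)>x)+C_K(n^{1/3}/x)^{2r}.
\]
Integrating, we get $\|U'\|_r\le16e_k+C_Kn^{1/3}$. This proves \eqref{eq:rec}.

\medskip
{\it Step 3.} Fix $K$ with $16(2/K)^{1/3}\le1/2$. We have $k\le2n/K$ in \eqref{eq:rec}, and $e_n\le\|\Lambda_n(A_n)\|_r\le CK$ for $n\le K$. Induction gives $e_n\le Cn^{1/3}$.

Now $F_n(A_n)-2A_n=\tH_n(A_n)-D_n(A_n)$ has norm at most $Cn^{1/3}$. By Brownian scaling,
\[
\big\|F_n(t)-2\sqrt{A_nt}\,\big\|_r\le Ct^{1/2}n^{-1/6}.
\]
By \eqref{eq:YH}, $Y_n$ is an affine combination of $F_n$ and $F_{n+1}$ with bounded coefficients, and $Y_N=F_N$. By \eqref{eq:close}, the numbers $\sqrt{A_n}$, $\sqrt{A_{n+1}}$ and $\sqrt{a_{1,n}}$ differ by at most $Cn^{-1/2}$. The upper bound follows.

\subsection{Proof of the lower bound}
Let $Y^{\rm st}$ denote the particles of the stationary solution $H$, and let $n$ be large. The difference $Y^{\rm st}_n-Y_n$ is a combination of $D_n$ and $D_{n+1}$ with bounded coefficients. By \eqref{eq:TV}, \eqref{eq:shift} and Step~3, its total variation on $[A_n,A_n+n^{2/3}]$ has mean at most $Cn^{1/3}$.

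Divide this interval into $K$ equal parts, where $K$ is a new constant. On one of them, say $[s_1,s_2]$, the increment of $Y^{\rm st}_n-Y_n$ has $L^1$ norm at most $Cn^{1/3}/K$. Apply \eqref{eq:L1} to $Y^{\rm st}$ with $m=n$. For $n^{2/3}\ge CK$, we obtain
\[
\Var\big(Y_n(s_2)-Y_n(s_1)\big)^{1/2}\ge\big(cK^{-1/2}-2CK^{-1}\big)\,n^{1/3}.
\]
Fix $K$ so that the bracket is positive. Then $\Var Y_n(s)\ge cn^{2/3}$ for $s=s_1$ or $s=s_2$, and both times are at most $Cn$. By scaling, $\Var Y_n(t)=(t/s)\Var Y_n(s)\ge ctn^{-1/3}$. \qed

\appendix
\section{}\label{app}

\begin{lemma}\label{lem:random}
Let $b$ be a diffusive process, $s\in\R$ and $h>0$. Then
\[
\Xi:=\sup_{x\in\R}\frac{|b(s+x)-b(s)|}{h^{1/2}(1+|x|/h)^{2/3}}
\]
satisfies $\|\Xi\|_r\le C$ for every $r$. Moreover, \eqref{eq:random} holds.
\end{lemma}

\begin{proof}
By Kolmogorov's continuity estimate, the supremum of $|b(s+x)-b(s)|$ over $|x|\le2^jh$ has norm at most $C(2^jh)^{1/2}$. Hence $\|\Xi\|_r\le C\sum_{j\ge0}2^{j/2-2j/3}\le C$. Taking $h=\|\xi\|_r$ and using H\"older's inequality,
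\[
\|b(s+\xi)-b(s)\|_r\le h^{1/2}\,\|\Xi\|_{3r}\,\big\|1+|\xi|/h\big\|_r^{2/3}\le Ch^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
In this proof, constants with a subscript $\eps$ may depend on $\eps$ and $N$.

\smallskip
{\it Construction.} The drift in \eqref{eq:soft} is Lipschitz. The difference $D$ of two solutions satisfies $D_1=0$ and
\begin{equation}\label{eq:lin}
\dot D_k=\bar\rho_k(t)\big((PD)_k-D_k\big),
\end{equation}
where $\bar\rho_k\in[\eps,1/\eps]$ is a difference quotient of $-\varphi_\eps$. The propagator of \eqref{eq:lin} is the transition function of a backward chain with rates $\bar\rho_k$. Any such chain is absorbed within unit time with probability at least $c_\eps$. So $D$ decays exponentially at a deterministic rate, and so does $\alpha^x_s-\delta_1$.

Start \eqref{eq:soft} at time $-R$ with all coordinates equal to $H_1(-R)$. By the decay just proved, these solutions converge as $R\to\infty$, almost surely and in every $L^r$. The limit is the required solution $H^\eps$.

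\smallskip
(i) The propagator is positive, so \eqref{eq:soft} obeys a comparison principle. The function $\varphi_\eps$ increases as $\eps$ decreases. The process $H$ is a supersolution, because $\varphi_\eps(z_k)\le0$ and $\Lambda_k$ is nondecreasing. Also $H_k\ge H_1$. Hence, as $\eps\downarrow0$, the processes $H^\eps$ increase to a limit $H^0\le H$. In particular they are locally bounded, uniformly in $\eps$.

Since $\varphi_\eps(z)\ge-\eps z$, the process $H^0_k-\beta_k$ is nondecreasing. The integral of $\eps^{-1}(z^\eps_k)^-$ over a bounded interval stays bounded, so $H^0\ge PH^0$ almost everywhere. The right-continuous version $\bar H$ of $H^0$ then satisfies $\bar H\ge P\bar H$ everywhere. Iterating this gives $\bar H_k\ge H_1$.

Let $\hat H$ denote the centers of mass of the Atlas model with speed $1$, started at time $-R$ with all particles at $H_1(-R)$. Put $m_k:=\sup_{[-R,R]}(\hat H_k-\bar H_k)^+$, so that $m_1=0$. Given $k\ge2$ and $t\in[-R,R]$, let $s$ be the last time in $[-R,t]$ at which $\hat H_k=(P\hat H)_k$. Then
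\[
(\hat H-\bar H)_k(t)\le(\hat H-\bar H)_k(s)\le\big(P(\hat H-\bar H)\big)_k(s)\le(Pm)_k .
\]
Thus $m\le Pm$, which forces $m=0$. Letting $R\to\infty$ gives $H\le\bar H$.

So $\bar H=H$. Since $H$ is continuous and $H^0-\beta$ is monotone, $H^0=H$. The convergence is locally uniform by Dini's theorem. It holds in $L^r$ by dominated convergence.

\smallskip
(ii) Shift $B$ by $\delta h$, where $h$ belongs to the Cameron--Martin space. This shifts $\beta_k$ by $\delta\eta_k$, where $\eta_k=\sum_{j\ge k}w_k(j)\sigma_jh_j$. The difference of the two solutions satisfies \eqref{eq:lin} with the additional forcing $\delta\dot\eta_k$. Therefore $H^\eps_n(t)-H_1(t)$ changes by
\[
\delta\int_{-\infty}^t\E^B\big[\dot\eta_{\bar J(s)}(s)-\dot\eta_1(s)\big]\,\md s,
\]
where $\bar J$ is the chain from $(n,t)$ with rates $\bar\rho_k$. This is at most $C_\eps|\delta|\,\|\dot h\|_{L^2}$ in absolute value. So the functional is Lipschitz in Cameron--Martin directions, and it belongs to $\mathbb D^{1,2}$.

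The process $z^\eps_k$ is a semimartingale with a nondegenerate Brownian part, so it spends no time at zero. Hence $\bar\rho_k\to\rho_k$ almost everywhere as $\delta\to0$. Dominated convergence now identifies the derivative. Adding the derivative of an increment of $\beta_1$ gives the stated formula.

\smallskip
(iii) Use the same sequence of ranks $J_i$ for the three walks, and let $S^\eps_i$ be the jump times of the soft walk. Condition on $B$ and $(J_i)$. We show by induction on $i$ that, for every $\gamma>0$,
\[
S^-_i-\gamma\le S^\eps_i\le S^+_i+\gamma
\]
with probability tending to one as $\eps\downarrow0$. This implies (iii).

Let $k=J_i$. By the one-sided continuity of $\phi^\pm_k$, there is $\gamma'>0$ such that
\[
\phi^+_k(S^+_i+\gamma')<S^+_{i+1}+\gamma,\qquad\phi^-_k(S^-_i-\gamma')>S^-_{i+1}-\gamma .
\]
We use the induction hypothesis with $\gamma'$.

On the interval $[S^+_{i+1}+\gamma,S^+_i+\gamma']$, which may be empty, we have $z_k>0$. So $\rho_k=\eps$ there for small $\eps$. The probability of a jump from $k$ in this interval tends to zero, which gives the upper bound on $S^\eps_{i+1}$.

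Over the interval $[S^-_{i+1}-\gamma,S^-_i-\gamma']$, the process $\Lambda_k$ has a positive increment. So the integral of $\eps^{-1}(z^\eps_k)^-$ over it stays bounded away from zero, while $(z^\eps_k)^-\to0$ uniformly. It follows that the integral of $\rho_k$ tends to infinity. The probability of crossing this interval without a jump tends to zero, which gives the lower bound.
\end{proof}

\end{document}
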